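# The exact $L^p$ norm of high powers of the complex Riesz transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carbonaro, Dragičević and Kovač determined the $L^p$ norm of the $k$-th power of the complex Riesz transform up to an absolute factor, and conjectured its exact value. We prove their formula for all $k\ge k_0$ and $p\ge p_0$, where $k_0$ and $p_0$ are absolute constants. This includes all sufficiently high powers of the Beurling–Ahlfors transform.

## 1. Introduction

Let $R=R_2+iR_1$ be the Fourier multiplier on $\mathbb C$ with symbol $\bar\xi/|\xi|$. Its square is the Beurling–Ahlfors transform. The problem of finding $\|R^k\|_p$ goes back to Iwaniec and Martin [IM]. This norm depends only on $|k|$ and is the same for conjugate exponents. We therefore take $k\ge1$, $p\ge2$ and $q=p/(p-1)$, and put
$$\gamma_k(p)=\frac{\Gamma(1/p)\,\Gamma(1/q+k/2)}{\Gamma(1/q)\,\Gamma(1/p+k/2)}.$$

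**Previous results.**

* $\|R^k\|_p$ is comparable to $k^{1-2/p}(p-1)$, and hence to $\gamma_k(p)$, with absolute constants. For even $k$ this is due to Dragičević, Petermichl and Volberg [DPV] and Dragičević [D]. For all $k$ it is the main theorem of Carbonaro, Dragičević and Kovač [CDK].
* $\|R^k\|_p\ge\gamma_k(p)$ for all $k\ge1$ and $p\ge2$; see [D] for even $k$ and [CDK, Theorem 6.1] in general. Equality was conjectured in [DPV] for even $k$ and in [CDK, Conjecture 1.5] for all $k$.
* The case $k=2$, namely $\|R^2\|_p=p-1$, is Iwaniec's conjecture. It was proved in September 2026 by Agazzi et al. [A+]. Iterating it gives only $(p-1)^{k/2}$ for even $k$.

To my knowledge, the exact norm was not known for any $k\ge3$ and $p>2$.

**Theorem 1.** *There are absolute constants $k_0,p_0$ such that, for every integer $k\ge k_0$ and every real $p\ge p_0$,*
$$\|R^k\|_p=\|R^k\|_q=\gamma_k(p).$$

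Some restriction on $k$ is necessary, because **the conjecture is false for $k=1$**. Indeed, $\|R\|_p\ge\|R_1\|_p=\cot(\pi/2p)\sim 2p/\pi$ as $p\to\infty$ (see [IM] and [CDK, §1.3]), whereas $\gamma_1(p)\sim p/2$. I have not computed $k_0$ or $p_0$, and the remaining cases with $k\ge3$ are not settled here.

**Method.** We prove an inequality at a single level and integrate over all levels. This scheme goes back to Burkholder, Šverák, and Baernstein and Montgomery-Smith, and is the one followed in [A+]. At a fixed level we replace $f$ by a function with the same transform outside an exceptional set, and apply Plancherel's theorem. This is the $L^2$ form of the Calderón–Zygmund method, as in work of C. Fefferman and Christ; see [BHV] for sharp versions for second-order operators. Writing a truncated kernel as the transform of a bump is a device used by Mateu and Verdera.

Two new points make the constant exact.

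1. Near an isolated peak of $f$ we subtract a power function, and convexity absorbs the error.
2. The exceptional discs are about $k$ times wider than the peaks. The area saved where they overlap pays for all interactions between peaks.

The proof does not use [A+].

## 2. Reduction to one level

Unless stated otherwise, planar integrals, convolutions and inner products are taken with respect to $dm=dA/\pi$. Thus the disc $D(z,r)$ has measure $r^2$. We write $F_r(z)=r^{-2}F(z/r)$. Put
$$n=k/2,\qquad \varepsilon=1/p\le\tfrac18,\qquad s=1-\varepsilon=1/q,\qquad \kappa=4s-1=3-4\varepsilon\ge\tfrac52 .$$

We choose four parameters in this order: $X$ large, $\delta$ small, $\eta$ small, $L$ large. Each depends only on the preceding ones. Then $n$ and $p$ are taken large in terms of these parameters, independently of each other. The constants $c,C$, and those implicit in $\asymp$, are absolute. The constants $c_X,C_X$ may depend on $X$.

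The operator $T=(-i)^kR^k$ is unitary on $L^2$, and it is principal-value convolution with
$$K(z)=n(\bar z/|z|)^k|z|^{-2}.$$
For $j\in\mathbb Z$ and $0<\operatorname{Re}u<1$, the Fourier transform of $(z/|z|)^j(\pi|z|^2)^{-u}$, taken with respect to $dA$, is
$$(-i)^{|j|}\frac{\Gamma(|j|/2+1-u)}{\Gamma(|j|/2+u)}(\xi/|\xi|)^j(\pi|\xi|^2)^{u-1};$$
see [SW, Theorem IV.4.1]. Therefore
$$T\big(a_n(u)|z|^{-2u}\big)=K(z)\Big(\frac{|z|}n\Big)^{2-2u},\qquad a_n(u)=n^{2u-1}\frac{\Gamma(u)\Gamma(n+1-u)}{\Gamma(1-u)\Gamma(n+u)}.\tag{1}$$
Put $\alpha=a_n(s)$ and
$$f_0=\alpha|z|^{-2s},\qquad g_0=Tf_0=K(z)(|z|/n)^{2\varepsilon}.$$
Then $|g_0|=\gamma_k(p)f_0=n^{-1}(|z|/n)^{-2s}$, and $\alpha/\varepsilon\to1$ as $n,p\to\infty$.

Let $\tau\ge1/6$ be a random variable with distribution function $w(t)=(1-\frac1{6t})_+^7$. Its moments are
$$M(u)=\mathbb E\,\tau^{-2u}=\frac{36^u\,7!}{(2u+1)\cdots(2u+7)},\qquad M(1)=1.$$
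Define the radial functions
$$H=T^*\big(w(|z|/n)K\big),\qquad h=T^*\big(w(|z|/n)g_0\big),\qquad b=h-f_0 .$$
For radial functions on the plane, a prime denotes differentiation in $x=|z|^2$.

**Lemma 2.** *For large $n$ and $p$ the following hold.*

*(a) $H(0)=\int H=1$ and $-H'\asymp(1+|z|)^{-5}$. Consequently $H\asymp(1+|z|)^{-3}$ and $1-H\asymp\min(1,|z|^2)$.*

*(b) Everywhere, $h\ge c(1+|z|)^{-3}$ and $-h'\ge c(1+|z|)^{-5}$. For $|z|\ge1$, we have $b\asymp|z|^{-2s-1}$ and $-b'\asymp|z|^{-2s-3}$.*

*(c) As $n,p\to\infty$, $h$ converges locally uniformly to a positive continuous function $H_\infty\le1$ with $H_\infty(0)=1$.*

*(d) There is a function $\psi$ with $T\psi=K$ on $\{|z|\ge n/12\}$ and $|\nabla^j\psi|\le C(1+|z|)^{-3}$ for $j\le2$.*

*Proof.* Write $h^{(1)}=H$ and $h^{(s)}=h$. Mellin inversion of $w$ and (1) give
$$h^{(\sigma)}=\frac1{2\pi i}\int_{\operatorname{Re}u=1/2}\frac{M(\sigma-u)}{\sigma-u}\,a_n(u)\,x^{-u}\,du .\tag{2}$$
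Here $T^*$ may be applied under the integral, which converges in $L^{3/2}+L^3$.

In the strip $-5/2\le\operatorname{Re}u\le7/4$, away from the poles, Stirling's formula gives $|a_n(u)|\le C(1+|u|)^{5/2}$ uniformly in $n\ge3$. It also gives $a_n(u)\to\Gamma(u)/\Gamma(1-u)$. The factor $M(\sigma-u)/(\sigma-u)$ is $O(|u|^{-8})$. We may therefore shift the contour in this strip and differentiate twice in $x$.

Shift to $\operatorname{Re}u=-5/2$, passing the poles $0,-1,-2$. This shows that, as $n,p\to\infty$, $h^{(\sigma)}$ converges in $C^2$ on compact subsets of $\{x\ge0\}$. Since $\Gamma(u)/\Gamma(1-u)$ is the Mellin transform of $J_0(2\sqrt x)$, the limit is
$$H_\infty=\int_0^{36}(1-\sqrt t/6)^7J_0(2\sqrt{xt})\,dt .$$
Up to positive scalings, $-H_\infty'$ is the Fourier transform on $\mathbb R^4$ of $(1-|\xi|)_+^7$.

Askey's theorem states that $(1-|\xi|)_+^l$ has nonnegative Fourier transform on $\mathbb R^d$ for integers $l\ge\lfloor d/2\rfloor+1$; see [W, Theorem 6.20]. Taking $l=3$ and $l=4$, we see that $-H'_\infty$ is a convolution of two nonnegative, nonzero, real-analytic functions. Hence $H_\infty'<0$ on $[0,\infty)$.

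Shifting instead to $\operatorname{Re}u=7/4$ gives
$$h^{(\sigma)}=a_n(\sigma)x^{-\sigma}-\tfrac76a_n(\sigma+\tfrac12)\,x^{-\sigma-1/2}+O(x^{-7/4}).$$
This expansion is uniform and may be differentiated. We have $a_n(1)=0$ and $a_n(\sigma+\frac12)\to-\frac14$. The expansion gives the estimates in (a) and (b) for large $x$, and the $C^2$ convergence gives them for the remaining $x$.

The residue at $u=0$ in (2) gives $H(0)=M(1)=1$. The value of the Mellin transform at $u=1$ gives $\int H=1$. This proves (a)–(c).

For (d), repeat the construction of $H$ with $w$ replaced by a smooth distribution function equal to $0$ on $[0,1/24]$ and to $1$ on $[1/12,\infty)$. The corresponding $M$ is entire and rapidly decreasing in vertical strips, so the shift to the right meets no pole. ∎

Define $\Psi$ and $\Phi$ on $[0,\infty)$ by
$$\Psi(t)=\mathbb E\min\big(t^2,\,n^{-2}\tau^{-4s}\big),\qquad \Phi(0)=0,\quad \Phi'(f_0(z))=2h(z).$$
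Since $f_0$ and $h$ both decrease in $|z|$, $\Phi$ is convex and increasing. Since $\alpha\to0$, Lemma 2(c) gives $\Phi'(t)\to2$ for each $t>0$. Put $c_*=\mathbb E\,\tau^{2-4s}$, which tends to $M(1)=1$. For large $n,p$ we thus have
$$\Phi(t)\ge(2-\eta)t\quad(t\ge\eta^3),\qquad |c_*-1|\le\eta .\tag{3}$$

A direct calculation gives
$$\int hf_0=\int w(|z|/n)|g_0|^2=\frac{c_*}{2s-1}.$$
Integration by parts in $x$ gives $\int\Phi(f_0)=2s\int hf_0$. Therefore
$$\int\Psi(|g_0|)=\int w(|z|/n)|g_0|^2+c_*=\int\Phi(f_0)<\infty .\tag{4}$$

**Theorem 3.** *For large $n$ and $p$, every $f\in C_c^\infty(\mathbb C)$ satisfies*
$$\int\Psi(|Tf|)\le\int\Phi(|f|).$$

*Proof of Theorem 1 from Theorem 3.* Let $C_\Psi=\int_0^\infty\Psi(t)t^{-q-1}dt$, and define $C_\Phi$ likewise. Apply Theorem 3 to $f/\lambda$ and integrate against $\lambda^{q-1}d\lambda$. This gives
$$C_\Psi\|Tf\|_q^q\le C_\Phi\|f\|_q^q .$$
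Identity (4) reads $q(\gamma_k(p)\alpha)^qC_\Psi=q\alpha^qC_\Phi$. Hence $\|T\|_q\le\gamma_k(p)$. The reverse inequality is the known lower bound stated in §1. ∎

## 3. A single peak

For $\beta\ge0$ let
$$\Upsilon(\beta)=\max_{0\le t\le5/4}\big(t^2+2t\beta-\Phi(t)\big),\qquad \vartheta=\frac{2s}{2s+1}.$$
The function $\Upsilon$ is nonnegative, convex and increasing, with $\Upsilon'\le5/2$.

Let $\beta_0=H_\infty(1)/4$ and suppose $0<\beta\le\beta_0$. At $t=f_0(z)$, the $t$-derivative of the expression being maximized is $2(\beta-b(z))$.

* For $t\ge\beta_0$, the expression is nonpositive by (3).
* For $\alpha\le t\le\beta_0$, we have $|z|\le1$. Thus $b(z)\ge h(1)-\beta_0>\beta_0$, and the expression is decreasing.
* For $t\le\alpha$, we have $|z|\ge1$, and $b(z)$ increases with $t$.

So the maximum is attained exactly at $t=f_0(z)$, where $|z|>1$ and $b(z)=\beta$. It follows that $\Upsilon(0)=0$, and that at such points
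$$\Upsilon(b)=2f_0h-f_0^2-\Phi(f_0),\qquad \Upsilon'(b)=2f_0 .\tag{5}$$
By Lemma 2(b),
$$\Upsilon''(\beta)\le C\beta^{\vartheta-1}\quad(0<\beta<\beta_0),\qquad \Upsilon'(\beta)\le C(\varepsilon\beta^\vartheta+\beta)\quad(\beta>0).\tag{6}$$
We take $X$ so large that $b\le\beta_0/2$ for $|z|\ge X/2$.

**Lemma 4.** *Let $Q$ be a disc with $D(0,X/2)\subset Q\subset D(0,2X)$. Let $f$ be bounded on $Q$, and put $e=(f-f_0)1_Q$. Suppose*
$$\int e=0,\qquad\int z\operatorname{Re}e=0,\qquad\int_Q|f|\le2,\qquad\int_Q|z|^2|f|\le\delta .$$
*Define*
$$v=f_01_Q+\psi*e,\qquad \theta^\tau=T^*(g_01_{|z|>n\tau})-f_0+v .$$
*Then $\theta^\tau\in L^2$ and $\mathbb E\theta^\tau=b+v$. Moreover:*

*(i) $T\theta^\tau=T(f1_Q)$ almost everywhere on $\{|z|>n\tau\}$.*

*(ii) $\|b\|_1+\|v\|_1\le C$, and $|v(z)|\le C|z|^{-3}$ for $|z|\ge1$.*

*(iii) $\displaystyle \mathbb E\|\theta^\tau\|_2^2+\int_{Q^c}\Upsilon(|b+v|)+c_*\le\int_Q\Phi(|f|)$.*

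*Proof.* Put $\tilde e=\psi*e$. Then $v-f_0=\tilde e-f_01_{Q^c}\in L^2$, so $\theta^\tau\in L^2$. The formula for its mean follows from the definition of $h$.

By Lemma 2(d), $T\tilde e=Te$ on $\{|z|\ge n/6\}$ once $n\ge24X$. This proves (i). Since $Th$ vanishes on $\{|z|<n/6\}$, it also gives
$$\int h\tilde e=\int he .\tag{7}$$

Consider the convexity deficit and the moments
$$\mathcal D=\int_Q\big[\Phi(|f|)-\Phi(f_0)-2h\operatorname{Re}e\big],\qquad \mathcal N=\int|z|^2|e|+\Big|\int_Qz\operatorname{Im}f\Big| .$$
We have $\Phi''(f_0)=2|z|^2|h'|/(sf_0)$. So for $z\in Q$, we have $\Phi''\ge c_X|z|^2/f_0(z)$ on the interval $[f_0(z)/2,2f_0(z)]$. By convexity, the integrand of $\mathcal D$ is at least
$$c_X|z|^2\frac{(|f|-f_0)^2}{|f|+f_0}+2h\,(|f|-\operatorname{Re}f).$$
Also $\big|f-|f|\big|^2=2|f|(|f|-\operatorname{Re}f)$, and $h\ge c_X$ on $Q$. The Cauchy–Schwarz inequality now gives
$$\mathcal N^2\le C_X\,\mathcal D\int_Q|z|^2(|f|+f_0)\le C_X\,\delta\,\mathcal D ,\tag{8}$$
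where we used $\int_Q|z|^2f_0\le C_X\varepsilon\le\delta$.

Taylor's formula for $\psi$ and the two moment conditions give $|\tilde e|\le C_X\mathcal N(1+|z|)^{-3}$. Clearly $\mathcal D\le C$. So for small $\delta$, (8) yields $|\tilde e|\le(1+|z|)^{-3}$ everywhere, and $|\tilde e|\le b/2$ on $Q^c$. Assertion (ii) follows once $\varepsilon X^2\le1$.

On $Q^c$ we have $v=\tilde e$ and $b^{\vartheta-1}\asymp|z|$. By (5), (6) and Taylor's formula,
$$\Upsilon(|b+v|)\le2f_0h-f_0^2-\Phi(f_0)+2f_0\operatorname{Re}\tilde e+C|z||\tilde e|^2\qquad\text{on }Q^c .$$
Expanding the square gives
$$\mathbb E\|\theta^\tau\|_2^2=\int w(|z|/n)|g_0|^2+\int_{Q^c}(f_0^2-2f_0h)+2\operatorname{Re}\int(h-f_01_{Q^c})\tilde e+\|\tilde e\|_2^2 .$$
Add these and use (4) and (7). The left side of (iii) is then at most
$$\int_Q\Phi(f_0)+2\operatorname{Re}\int he+C_X\mathcal N^2=\int_Q\Phi(|f|)-\mathcal D+C_X\mathcal N^2 .$$
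For small $\delta$, (8) finishes the proof. ∎

## 4. Interactions

For $l=1,2$, let $y_l\in\mathbb C$, $r_l>0$ and $\varepsilon_l\in\{0,\varepsilon\}$. Assume $d=|y_1-y_2|>0$.

* If $\varepsilon_l=0$, let $\phi_l$ be the unit mass at $y_l$, and let $\phi_l^\sharp=H_{r_l}(\cdot-y_l)$.
* If $\varepsilon_l=\varepsilon$, let $\phi_l=(f_0)_{r_l}(\cdot-y_l)$ and $\phi_l^\sharp=h_{r_l}(\cdot-y_l)$.

In both cases put
$$g_l=T\phi_l=K(z-y_l)\Big(\frac{|z-y_l|}{nr_l}\Big)^{2\varepsilon_l},\qquad g_l^\tau=g_l1_{|z-y_l|>n\tau r_l},\qquad w_l=w\Big(\frac{|z-y_l|}{nr_l}\Big).$$
Then $T\phi_l^\sharp=w_lg_l$.

**Lemma 5.** *We have*
$$\mathbb E\langle g_1^\tau,g_2^\tau\rangle=\int\min(w_1,w_2)g_1\bar g_2=\langle\phi_1^\sharp,\phi_2\rangle+\langle\phi_1,\phi_2^\sharp\rangle-\langle\phi_1,\phi_2\rangle+J,$$
*where $|J|\le Cd^{-2}Y$ and $Y=(r_1/d)^{1/2-2\varepsilon_1}(r_2/d)^{1/2-2\varepsilon_2}$.*

*Proof.* The first equality is Fubini's theorem. For the second, write
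$$\min(w_1,w_2)=w_1+w_2-1+\min(1-w_1,1-w_2).$$
Interpret integrals as principal values at $y_1$ and $y_2$. The first three terms give the three pairings, by Plancherel's theorem. To justify this, mollify and pass to the limit: each distribution is in $L^2$ away from its own centre, and is $C^1$ near the other centre. It remains to estimate
$$J=\mathrm{p.v.}\int\min(1-w_1,1-w_2)\,g_1\bar g_2 .$$

Use the coordinates $te^{i\varphi}=(z-y_1)/(z-y_2)$, and put $\Delta=|1-te^{i\varphi}|$. Then $|z-y_1|=td/\Delta$, $|z-y_2|=d/\Delta$, and
$$K(z-y_1)\overline{K(z-y_2)}\,dm=\frac{n^2}{\pi d^2}e^{-ik\varphi}\,d\varphi\,\frac{dt}t .$$
The principal value is obtained by integrating first in $\varphi$, because the circles $t=\text{const}$ are asymptotically centred at $y_1$ as $t\to0$ and at $y_2$ as $t\to\infty$. By symmetry it suffices to treat $t\le1$.

The remaining factor in the integrand is $F_t(n\Delta)$, where
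$$F_t(u)=\big(1-w(\Lambda/u)\big)\,u^{-2\varepsilon_1-2\varepsilon_2}(td/r_1)^{2\varepsilon_1}(d/r_2)^{2\varepsilon_2},\qquad\Lambda=\max(td/r_1,\,d/r_2).$$
We have $|(x\partial_x)^j(1-w(x))|\le C/x$ for $0\le j\le4$, and $\Lambda\ge d\sqrt{t/(r_1r_2)}$. Hence, with $\nu=1-2\varepsilon_1-2\varepsilon_2\in[\frac12,1]$,
$$|u^jF_t^{(j)}(u)|\le CYt^{-1/2}u^\nu\qquad(0\le j\le4).$$

Split $F_t$ with a fixed smooth cutoff into parts supported in $u\le2$ and in $u\ge1$. The first part lives on a set of $(t,\varphi)$-area $O(n^{-2})$ near $t=1$. It contributes at most $Cd^{-2}Y$.

In the second part, integrate by parts four times in $\varphi$. Since $|\partial_\varphi^j\Delta|\le Ct\Delta^{1-j}$ for $1\le j\le4$, its contribution is at most
$$C\frac{n^2}{d^2}\,Y\,n^{\nu-4}\iint_{t\le1,\ \Delta\ge1/n}t^{-1/2}\Delta^{\nu-4}\,dt\,d\varphi\le Cd^{-2}Y.\qquad∎$$

The next lemma bounds the sum of all pair interactions by keeping only the strongest one for each peak.

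**Lemma 6.** *Let $z_1,\dots,z_N$ be distinct points and let $r_1\ge\dots\ge r_N>0$. Put $d_{ij}=|z_i-z_j|$ and $\ell_j=\min_{i<j}d_{ij}/r_i$, with $\ell_1=\infty$. Then*
$$\mathcal I:=\sum_{i<j}r_j^2(r_i/d_{ij})^\kappa\le C\sum_jr_j^2\ell_j^{-\kappa}.$$

*Proof.* Let $P(t)$ be the sum of $r_j^2$ over all pairs $i<j$ with $d_{ij}\le tr_i$. Then $\mathcal I=\kappa\int_0^\infty P(t)t^{-\kappa-1}dt$.

For each such pair, $D(z_j,tr_j)\subset D(z_i,2tr_i)$. Therefore $t^2P(t)\le\frac12\int W(W-1)$, where $W=\sum_j1_{D(z_j,2tr_j)}$.

For any $\lambda$, the discs $D(z_j,\lambda r_j/2)$ with $\ell_j\ge\lambda$ are disjoint. So the terms with $\ell_j\ge4t$ contribute at most $1$ to $W$. If $W_0$ is the sum of the other terms, then $t^2P(t)\le\|W_0\|_2^2$.

For disjoint discs $D_j$ and $\Lambda\ge1$, duality with the uncentred maximal function gives Bojarski's inequality
$$\Big\|\sum1_{\Lambda D_j}\Big\|_2\le C\Lambda^2\Big\|\sum1_{D_j}\Big\|_2 .$$
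Apply it to each family $2^l\le\ell_j<2^{l+1}$, and let $m_l$ be the sum of $r_j^2$ over that family. We obtain
$$P(t)\le Ct^2\Big(\sum_{2^l\le4t}2^{-l}m_l^{1/2}\Big)^2\le Ct^{9/4}\sum_{2^l\le4t}2^{-9l/4}m_l .$$
Since $\kappa\ge5/2$, integration gives $\mathcal I\le C\sum_l2^{-\kappa l}m_l$. ∎

## 5. Proof of Theorem 3

Fix $f\in C_c^\infty$ and let $d\mu=|f|\,dm$.

### Step 1. Selecting the peaks

Choose $r_0>0$ such that $\|H_r*|f|-|f|\|_\infty\le\eta$ for $r\le r_0$. The set
$$\mathcal P=\{(z,r):r\ge r_0,\ H_r*|f|(z)\ge1\}$$
is compact. Successively choose $(z_j,r_j)\in\mathcal P$ with $r_j$ maximal subject to $|z_j-z_i|\ge\eta Lr_i$ for all $i<j$. The process stops after finitely many steps. We have $r_1\ge r_2\ge\cdots$ and, in the notation of Lemma 6, $\ell_j\ge\eta L$.

By maximality, $H_r*|f|(z_j)\le1$ for $r\ge r_j$, with equality at $r=r_j$. Hence $\mu(D(z_j,r))\le Cr^2$ for $r\ge r_j$.

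The discs $V_j=D(z_j,r_j/\eta)$ are disjoint once $\eta^2L\ge2$. Summing over dyadic annuli gives
$$H_{r_j}*(|f|1_{V_j^c})(z_j)\le C\eta,\qquad \mu(V_j)\ge\int_{V_j}H\Big(\frac{y-z_j}{r_j}\Big)d\mu\ge(1-C\eta)r_j^2 .\tag{9}$$

Define $r^*(y)=\max_j(r_j-|y-z_j|/L)_+$, with $r^*=0$ if there are no peaks. We claim that
$$H_r*|f|(y)\le1+3\eta\qquad\text{whenever }r\ge r^*(y),\ r>0 .\tag{10}$$
If no pair $(y,t)$ belongs to $\mathcal P$, this follows from the choice of $r_0$. Otherwise take the largest such $t$. The first $i$ with $|y-z_i|<\eta Lr_i$ has $r_i\ge t$, so $r^*(y)\ge(1-\eta)t$. Now use $H_r\le(1-\eta)^{-2}H_{r/(1-\eta)}$.

In particular, $|f|\le5/4$ wherever $r^*=0$.

### Step 2. Good peaks

Call $j$ *isolated* if $\ell_j\ge4L$, and *light* if $\mu(V_j)\le(1+\delta^4)r_j^2$. Call it *good* if it is isolated and light and $|H_{r_j}*f(z_j)|\ge1-\delta$. All other indices are *bad*.

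For light $j$, (9) and Lemma 2(a) give
$$\int_{V_j}\min\big(1,|y-z_j|^2/r_j^2\big)\,d\mu\le C\delta^4r_j^2 .\tag{11}$$

For good $j$, put $Q_j=D(z_j,Xr_j)\subset V_j$. We claim that there are $\zeta_j$, $\rho_j$ and a unimodular $\omega_j$ with
$$|\zeta_j-z_j|+|\rho_j-r_j|\le10^{-3}r_j$$
such that Lemma 4 applies to $\bar\omega_jf(\zeta_j+\rho_j\,\cdot)$ on the disc $(Q_j-\zeta_j)/\rho_j$.

To see this, normalize $z_j=0$ and $r_j=1$. By (9) and (11), $\int_{Q_j}f=\omega_ja$ with $|\omega_j|=1$, $a>0$ and $|a-1|\le2\delta$. Also $\int_{Q_j}|z|^2d\mu\le C_X\delta^4$. Hence
$$z_*=a^{-1}\int_{Q_j}z\operatorname{Re}(\bar\omega_jf)$$
satisfies $|z_*|\le C_X\delta^2$.

For $|\zeta|\le1$, consider the barycentre of $f_0(\cdot-\zeta)1_{Q_j}$. It depends continuously on $\zeta$, lies in $\mathbb R\zeta$ by symmetry, and is within $C_X\varepsilon$ of $\zeta$. By the intermediate value theorem, it equals $z_*$ for some $\zeta_j$ with $|\zeta_j|\le C_X(\delta^2+\varepsilon)$.

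Choose $\rho_j$ so that $\rho_j^{2s}\int_{Q_j}f_0(\cdot-\zeta_j)=a$. This integral tends to $1$ as $n,p\to\infty$, so $|\rho_j-1|\le C\delta$. Both moment conditions of Lemma 4 now hold. Its two size conditions follow from lightness and (11). This proves the claim.

Let $\theta_j^\tau,b_j,v_j$ be the functions of Lemma 4, transported back by $F\mapsto\omega_jF((\cdot-\zeta_j)/\rho_j)$. For bad $j$, put $\zeta_j=z_j$ and $\rho_j=r_j$.

### Step 3. The exceptional set

Put $E_j^\tau=D(\zeta_j,n\tau\rho_j)$ and $E^\tau=\bigcup_jE_j^\tau$. Let
$$r(y)=\max_j\chi_j\,(r_j-|y-z_j|/L)_+,$$
where $\chi_j=0.99$ for good $j$ and $\chi_j=1$ for bad $j$. This function is $1/L$-Lipschitz, and $0.99r^*\le r\le r^*$. By (10), whenever $r(y)>0$,
$$H_{r(y)}*|f|(y)\le1.03,\qquad \mu(D(y,t))\le Ct^2\quad(t\ge r(y)).\tag{12}$$
Take $n\ge100L$. Then $D(y,n\tau r(y))\subset E_j^\tau$ for any $j$ attaining the maximum in $r(y)$.

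Let $\mathcal Q$ be the union of the $Q_j$ over good $j$. For $0<\varsigma<r_0/2$ put
$$A=\big(\{r=0\}\cup\{|f|\le\eta^3\}\big)\setminus\mathcal Q,\qquad B=\{r\ge\varsigma,\ |f|>\eta^3\}\setminus\mathcal Q .$$
As $\varsigma\to0$, the function $f^\varsigma=f1_{A\cup B\cup\mathcal Q}$ tends to $f$ in $L^2$. By Fatou's lemma it suffices to prove $\int\Psi(|Tf^\varsigma|)\le\int\Phi(|f|)$.

Define
$$K_y^\tau(z)=K(z-y)1_{|z-y|>n\tau r(y)},\qquad \theta_B^\tau=T^*\int_Bf(y)K_y^\tau\,dm(y),$$
$$F^\tau=f1_A+\sum_{j\text{ good}}\theta_j^\tau .$$
By Lemma 4(i), $Tf^\varsigma=T(F^\tau+\theta_B^\tau)$ outside $E^\tau$. Plancherel's theorem therefore gives
$$\int\Psi(|Tf^\varsigma|)\le\mathbb E\|F^\tau+\theta_B^\tau\|_2^2+n^{-2}\,\mathbb E\big[\tau^{-4s}m(E^\tau)\big].$$

If $n\tau\ge4\ell_j$, then $D(z_j,n\tau r_j/2)$ lies both in $E_j^\tau$ and in some $E_i^\tau$ with $i<j$. Hence
$$\int\Psi(|Tf^\varsigma|)\le\mathbb E\|F^\tau+\theta_B^\tau\|_2^2+c_*\sum_j\rho_j^2-\sum_jS_j ,\tag{13}$$
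where the saving from the overlap is
$$S_j=\tfrac14r_j^2\,\mathbb E\big[\tau^{2-4s}1_{n\tau\ge4\ell_j}\big]\ge c\,r_j^2\min\big(1,(n/\ell_j)^\kappa\big).$$
The lower bound holds because the density of $\tau$ is comparable to $t^{-2}$ for $t\ge1$.

If $j$ is not isolated, then $S_j=c_*r_j^2/4\ge r_j^2/5$. Since $\ell_j\ge\eta L$ and $n\ge\eta L$, Lemma 6 gives
$$\mathcal I\le C(\eta L)^{-5/2}\sum_jS_j .\tag{14}$$

### Step 4. The good peaks and the set $A$

We claim that
$$\mathbb E\|F^\tau\|_2^2+c_*\sum_{j\text{ good}}\rho_j^2\le\int_{A\cup\mathcal Q}\Phi(|f|)+C\mathcal I .\tag{15}$$
In this step all indices are good. For $i<j$ write $I_{ij}=r_j^2(r_i/d_{ij})^\kappa$. Since $\kappa\ge2$, also $r_i^2(r_j/d_{ij})^\kappa\le I_{ij}$.

Expand $\mathbb E\langle\theta_i^\tau,\theta_j^\tau\rangle$ and use Lemma 5 with $\varepsilon_1=\varepsilon_2=\varepsilon$. After cancellation,
$$\mathbb E\langle\theta_i^\tau,\theta_j^\tau\rangle=\omega_i\bar\omega_j\rho_i^2\rho_j^2J+\langle b_i,v_j\rangle+\langle v_i,b_j\rangle+\langle v_i,v_j\rangle .$$
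The first term is $O(I_{ij})$. By Lemmas 2(b) and 4(ii), $b_i$ and $v_i$ have $L^1$ norm at most $Cr_i^2$, and
$$|b_i|+|v_i|\le C(r_i/|z-z_i|)^{2s+1}\qquad\text{for }|z-z_i|\ge2r_i .$$
Split the plane along the perpendicular bisector of $z_i$ and $z_j$. Since $2s+1\ge\kappa$, the other three terms are also $O(I_{ij})$.

Put $\beta_j=|b_j+v_j|$. Since $|f|\le5/4$ on $A$, the definition of $\Upsilon$ now gives
$$\mathbb E\|F^\tau\|_2^2\le\int_A\Phi(|f|)+\int_A\Upsilon\Big(\sum_j\beta_j\Big)+\sum_j\mathbb E\|\theta_j^\tau\|_2^2+C\mathcal I .$$
At each point, add the numbers $\beta_j$ in decreasing order. By (6) and the subadditivity of $t\mapsto t^\vartheta$,
$$\Upsilon\Big(\sum_j\beta_j\Big)\le\sum_j\Upsilon(\beta_j)+C\sum_{i<j}\Big[\varepsilon\min\big(\beta_i\beta_j^\vartheta,\beta_i^\vartheta\beta_j\big)+\beta_i\beta_j\Big].$$
As above, $\int\beta_i\beta_j\le CI_{ij}$.

For the other term put $t=r_i/d_{ij}$. On the part of $A$ nearer to $z_j$ than to $z_i$, we have $\beta_i\le Ct^{2s+1}$. With $x=|z-z_j|^2/r_j^2$, the integral over that part is at most
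$$C\varepsilon r_j^2\Big(t^{2s+1}\int_0^{t^{-2}}x^{-s}dx+t^{2s}\int_{t^{-2}}^\infty x^{-s-1/2}dx\Big)\le Cr_j^2t^\kappa=CI_{ij}.$$
The other half-plane is symmetric. Applying Lemma 4(iii) to each good peak now proves (15).

### Step 5. The set $B$

Put $U(y)=|H_{r(y)}*(f1_B)(y)|$. We estimate the three terms that contain $\theta_B^\tau$.

*The square of $\theta_B^\tau$.* For distinct $y_1,y_2\in B$ let
$$G=\mathbb E\langle K_{y_1}^\tau,K_{y_2}^\tau\rangle-H_{r(y_1)}(y_1-y_2),\qquad d=|y_1-y_2|,\qquad \bar r=\max(r(y_1),r(y_2)).$$
Lemma 5 with $\varepsilon_1=\varepsilon_2=0$ gives $|G|\le C\bar r/d^3$.

If $d\le L^{1/4}\bar r$, write instead, in the notation of §4,
$$G=\int\big(\min(w_1,w_2)-w_1\big)g_1\bar g_2 .$$
The Lipschitz bound on $r$, together with $n\ge L$, gives $|w_1-w_2|\le CL^{-3/4}$. The integrand is supported in $|z-y_1|\ge nr(y_1)/6$, where $|g_2|\le4|g_1|$. So $|G|\le CL^{-3/4}\bar r^{-2}$.

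In all cases, therefore, $|G|\le C\bar r(d+L^{1/4}\bar r)^{-3}$. Integrate first in the variable with the smaller value of $r$, and use (12). This gives
$$\mathbb E\|\theta_B^\tau\|_2^2\le\int_BU\,d\mu+CL^{-1/4}\mu(B).$$

*The interaction with $A$.* For $y\in B$, the function $r$ is positive on $D(y,Lr(y))$. So $|f1_A|\le\eta^3$ on that disc, and
$$|\langle f1_A,\mathbb E\theta_B^\tau\rangle|\le\int_BH_{r(y)}*|f1_A|(y)\,d\mu(y)\le C(\eta^3+L^{-1})\mu(B).$$

*The interaction with a good peak $i$.* Apply Lemma 5 with $\varepsilon_1=\varepsilon$ and $\varepsilon_2=0$. It gives
$$P_i(y):=\mathbb E\langle T\theta_i^\tau,K_y^\tau\rangle=b_i(y)+H_{r(y)}*v_i(y)+\omega_i\rho_i^2J .$$
Put $d=|y-z_i|$ and $\bar r=\max(r_i,r(y))$, and suppose $d\ge4\bar r$. Splitting the convolution at $|z-z_i|=d/2$, Lemma 4(ii) bounds it by $Cr_i^2\bar r/d^3$. Together with the bounds for $b_i$ and $J$, this gives
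$$|P_i(y)|\le C(r_i/d)^2(\bar r/d)^{\kappa-2}.\tag{16}$$

Call $i$ *near* $y\in B$ if $d<2Lr_i$. Good peaks are isolated, so at most one of them is near $y$, and for that one $r(y)\le r_i$. Also $d\ge Xr_i$, since $y\notin Q_i$. Thus $2|P_i(y)|\le CX^{-2}\le1/10$ for large $X$.

If moreover $y\in V_j$ with $j$ bad, then $d\ge d_{ij}/2\ge\eta Lr_i/2$. In that case $2|P_i(y)|\le\eta$.

If $i$ is not near $y$, let $j$ attain the maximum in $r(y)$. Then $j\ne i$, $y\in D(z_j,Lr_j)$ and $r(y)\le r_j$. Furthermore $d\ge d_{ij}/2$. For $j<i$ this follows from the isolation of $i$, and for $j>i$ it follows from $|y-z_j|\le Lr_i\le d/2$. Since $\mu(D(z_j,Lr_j))\le CL^2r_j^2$, (16) shows that all these terms together contribute at most $CL^2\mathcal I$ to $\sum_i\int_B|P_i|\,d\mu$.

Let $V$ be the union of the $V_j$ over bad $j$. Combining the three estimates, we obtain
$$\mathbb E\|F^\tau+\theta_B^\tau\|_2^2\le\mathbb E\|F^\tau\|_2^2+\int_B\Big(U+\tfrac1{10}1_{V^c}+C\eta\Big)d\mu+CL^2\mathcal I .\tag{17}$$

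### Step 6. Conclusion

By (14), $L^2\mathcal I\le C\eta^{-5/2}L^{-1/2}\sum_jS_j$. So for large $L$, half of $\sum_jS_j$ absorbs the $\mathcal I$-terms in (15) and (17).

By (3), $\int_B\Phi(|f|)\ge(2-\eta)\mu(B)$. By (12), the integrand in (17) is less than $2-\eta$ on $B\setminus V$. In view of (13), (15) and (17), it remains to prove, for each bad $j$,
$$\int_{B\cap V_j}(2-C\eta-U)\,d\mu+\tfrac12S_j\ge(1+\eta)r_j^2 .\tag{18}$$

Normalize $z_j=0$ and $r_j=1$. The disc $V_j$ misses $\mathcal Q$, and $r\ge\varsigma$ on it. So $|f|\le\eta^3$ on $V_j\setminus B$, and (9) gives
$$\mu(B\cap V_j)\ge\mu(V_j)-\eta\ge1-C\eta .$$

*Case 1: $j$ is not isolated.* Here $U\le1.03$ and $S_j\ge1/5$. The left side of (18) is at least $1.07-C\eta$, which suffices.

In the other two cases $j$ is isolated. On $V_j$, the terms with $i<j$ in the definition of $r^*$ vanish. Those with $i>j$ are at most $1-\eta+1/(\eta L)\le1-|y|/L$. Hence $r(y)=r^*(y)=1-|y|/L$ on $V_j$, and (10) gives $U\le1+3\eta$ there.

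*Case 2: $j$ is isolated but not light.* The left side of (18) is at least $(1-C\eta)(1+\delta^4-\eta)$. This suffices when $\eta$ is small compared with $\delta^4$.

*Case 3: $j$ is isolated and light, but $|H*f(0)|<1-\delta$.* By (9), $U(0)\le1-\delta+C\eta$. For $|y|\le1$, Lemma 2(a) gives
$$|H_{r(y)}(y-z)-H(z)|\le C|y|H(z).$$
Since $H*|f|(0)=1$, it follows that
$$U(y)\le1-\delta+C\eta+C\min(1,|y|)\qquad\text{on }V_j .$$
By (11) and Cauchy–Schwarz, $\int_{V_j}\min(1,|y|)\,d\mu\le C\delta^2$. So the left side of (18) is at least $1+\delta-C\delta^2-C\eta$, which again suffices.

This proves Theorem 3, and with it Theorem 1. ∎

## 6. A consequence for the Fourier transform

Letting $k\to\infty$ gives the best constant in the planar Hardy–Littlewood (Pitt) inequality for $q$ near $1$. In this section we use Lebesgue measure, and $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$.

**Corollary 7.** *For $p\ge p_0$ and $q=p/(p-1)$,*
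$$\int_{\mathbb R^2}|\hat f(\xi)|^q(\pi|\xi|^2)^{q-2}d\xi\le\Big(\frac{\Gamma(1/p)}{\Gamma(1/q)}\Big)^q\int_{\mathbb R^2}|f|^q ,$$
*and the constant is optimal.*

*Proof.* By density, take $f\in C_c^\infty$. For $z\ne0$, the formula for $K$ gives, as $n\to\infty$,
$$n|Tf(nz)|\to\frac1{\pi|z|^2}\Big|\int e^{2i\operatorname{Im}(y/z)}f(y)\,dA(y)\Big|=\pi|\xi|^2|\hat f(\xi)| .$$
Here $z\mapsto\xi$ is an inversion composed with an orthogonal map, with $|\xi|=1/(\pi|z|)$. So $dA(z)=(\pi|\xi|^2)^{-2}dA(\xi)$. The inequality follows from Fatou's lemma and Theorem 1, because $n^{1-2/q}\gamma_k(p)\to\Gamma(1/p)/\Gamma(1/q)$.

For optimality take $f=\int_{1/N}^Nt^{1/q-1}e^{-\pi t|x|^2}dt$. Then $\hat f=\int_{1/N}^Nt^{1/p-1}e^{-\pi t|\xi|^2}dt$. As $N\to\infty$, the integrals on the left and right are asymptotic to $2\Gamma(1/p)^q\log N$ and $2\Gamma(1/q)^q\log N$, respectively. ∎

## References

[A+] A. Agazzi, K. Astala, R. Bañuelos, et al., *Sharp Higher Integrability Theory, Part I: The $L^p$-norm of the Beurling–Ahlfors transform*, arXiv:2609.28311.

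[BHV] R. Bañuelos, M. Hormozi, A. Volberg, *The Brézis–Strauss decomposition and its applications*, arXiv:2612.06870.

[CDK] A. Carbonaro, O. Dragičević, V. Kovač, *Sharp $L^p$ estimates of powers of the complex Riesz transform*, arXiv:2109.08369.

[D] O. Dragičević, *Some remarks on the $L^p$ estimates for powers of the Ahlfors–Beurling operator*, Arch. Math. 96 (2011).

[DPV] O. Dragičević, S. Petermichl, A. Volberg, *A rotation method which gives linear $L^p$ estimates for powers of the Ahlfors–Beurling operator*, J. Math. Pures Appl. 86 (2006).

[IM] T. Iwaniec, G. Martin, *Riesz transforms and related singular integrals*, J. Reine Angew. Math. 473 (1996).

[SW] E. M. Stein, G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton University Press, 1971.

[W] H. Wendland, *Scattered Data Approximation*, Cambridge University Press, 2005.
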